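\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\ML}{ML}
\DeclareMathOperator{\meas}{meas}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\title{The second term in the lonely runner problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J71, 11B75}

\begin{document}

\begin{abstract}
Let $V$ be a set of $n$ positive integers, $n$ large. We show that, for some
real $t$, each of the numbers $tv$, $v\in V$, is at distance greater than
$\frac{1}{2n}+\frac{1}{n^{1+o(1)}}$ from the nearest integer. The exponent $1$
in the second term is best possible, and improves on the exponent $\frac53$
obtained by Bedert.

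It follows that, among $n+1$ runners with distinct real speeds who start
together on a circle of length $1$, each is at some time this far from all the
others.
\end{abstract}
\maketitle

\section{Introduction}

In 1967 J. M. Wills (\cite{W}) asked how far from the integers one can keep $n$
given multiples of a real number. Write $\|x\|$ for the distance from $x$ to
$\Z$. For a finite set $V$ of positive integers, put
\[
\ML(V)=\max_{t\in\R}\,\min_{v\in V}\|tv\|,\qquad
\kappa_n=\inf_{|V|=n}\ML(V).
\]
The set $\{1,\dots,n\}$ shows that $\kappa_n\le\frac1{n+1}$. The lonely runner
conjecture, due to Wills and to Cusick (\cite{C}), asserts that equality holds.
In the other direction, the condition $\|tv\|\le\delta$ holds on a part of
$\R/\Z$ of measure $2\delta$, and so the union bound gives
$\kappa_n\ge\frac1{2n}$.

We determine, up to a factor $n^{o(1)}$, how much this trivial bound loses.

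\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all sufficiently large $n$,
every set $V$ of $n$ positive integers satisfies
\[
\ML(V)>\frac1{2n}+n^{-1-C/\sqrt{\log\log n}} .
\]
In particular, $\kappa_n-\frac1{2n}=n^{-1+o(1)}$.
\end{theorem}

No assumption is made on the size of the elements of $V$.

The conjecture has been verified for small $n$; see the survey \cite{PS2} and
the computer-assisted work beginning with \cite{R}. For large $n$, Chen
(\cite{Ch}), Chen and Cusick (\cite{CC}) and Perarnau and Serra (\cite{PS})
obtained gains of order $n^{-2}$ over the trivial bound. Tao (\cite{T}) studied
triple intersections of the sets $\{t:\|tv\|\le\delta\}$ and proved that
\[
\kappa_n\ge\frac1{2n}+\frac{c\log n}{n^2(\log\log n)^2}
\]
for large $n$. Bedert (\cite{B}) was the first to gain a power of $n$. He used
Riesz products for sets of large additive dimension and reduction modulo a
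prime for the others, and showed that
\[
\kappa_n\ge\frac1{2n}+\frac1{n^{5/3+o(1)}} .
\]
This is the strongest earlier bound for general $n$ known to us.

Our proof resembles in outline the proof by Helfgott and Rudnev (\cite{HR}) of a
Beck-type theorem in $\mathbb F_p$. There, a shortage of lines forces an excess
of collinear triples, and these are read as solutions of a linear equation. The
argument ends with a dichotomy on a quotient set $\frac{Y-Y}{Y-Y}$, based on the
fact that the sums $y_1+\xi y_2$ are all distinct when $\xi$ lies outside that
set. Here, a shortage of overlaps forces an excess of triples of speeds
satisfying a linear equation with small coefficients. Our dichotomy has a similar form,
with $Y$ an interval of integers and $\xi$ a ratio of two speeds. If many ratios
lie outside the quotient set, the distinctness of the sums lets us lift the
speeds, locally, to the plane $\Q^2$, where the triples can be counted almost
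exactly. If many ratios lie inside it, we find a lonely time by working modulo a
prime slightly larger than $n$. No sum-product estimate is needed.

Theorem \ref{main} gives the following statement about the runners themselves.

\begin{theorem}\label{runners}
Let $C$ be as in Theorem \ref{main}, and let $n$ be sufficiently large. Suppose
that $n+1$ runners with distinct constant real speeds start from the same point
of a circle of length $1$. Then each of them is, at some time, at distance
greater than $\frac1{2n}+n^{-1-C/\sqrt{\log\log n}}$ from all the others.
\end{theorem}

The deduction is standard, and is given in the last section.

\begin{remark}
We do not prove the lonely runner conjecture, nor that $\kappa_n\ge\frac{1+c}{2n}$
for a fixed $c>0$. Case (i) of our proof falls short of the latter bound by a
power of $\log n$. The larger loss in Theorem \ref{main} arises in Case (ii),
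from Lemma \ref{balls} and the divisor bound.
\end{remark}

\subsection{Acknowledgments}
The quotient set dichotomy used in \cite{HR} goes back to Bourgain, Katz and Tao
(\cite{BKT}) and Garaev (\cite{G}). The idea of bounding the overlap from below
by means of a third moment is Tao's (\cite{T}). Times with a prime denominator
are an old device in this problem; the use of them closest to ours is in
\cite{B}. Lemma \ref{balls} is the ball-growing argument of Awerbuch (\cite{A}).

\section{Background in number theory and combinatorics}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $|X|\le CY$ for an absolute
constant $C$. The cardinality of a finite set $S$ is $|S|$, and $\meas$ is
Lebesgue measure on $\R/\Z$. Throughout, $n$ is larger than an absolute
constant, and $\frac1{2n}\le\delta\le\frac1n$. For a positive integer $v$, let
\[
B_v=\{t\in\R/\Z:\ \|tv\|\le\delta\},\qquad\text{so that}\quad\meas B_v=2\delta .
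\]

We begin with two familiar estimates for the intersections of these sets.

\begin{lemma}\label{bohr}
\textup{(a)} If the numerator or the denominator of $v'/v$, in lowest terms, is
at least $2n$, then $\meas(B_v\cap B_{v'})\ge2\delta^2$.

\textup{(b)} For any positive integers $v_1,v_2,v_3$,
\[
\meas(B_{v_1}\cap B_{v_2}\cap B_{v_3})\ll n^{-3}
\bigl|\{m\in\Z^3:\ \max_i|m_i|\le n,\ \textstyle\sum_i m_iv_i=0\}\bigr| .
\]
\end{lemma}

\begin{proof}
(a) Multiplication by a positive integer preserves measure, so we may take
$v,v'$ coprime, with $v'\ge2n\ge1/\delta$. The points of $B_{v'}$ are
$t=(j+\theta)/v'$, where $j\in\Z/v'\Z$ and $|\theta|\le\delta$. For fixed
$\theta$, the values $tv$ run over a coset of $\frac1{v'}\Z/\Z$. At least
$2\delta v'-1\ge\delta v'$ of them satisfy $\|tv\|\le\delta$. Now integrate over
$\theta$.

(b) Let $M=\lfloor n/2\rfloor$. The Fej\'er kernel
$\sum_{|m|<M}(1-|m|/M)e^{2\pi im\theta}$ is non-negative, and is at least
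$4M/\pi^2$ when $\|\theta\|\le1/n$. Use it to majorise each of the three
indicator functions, and integrate the product.
\end{proof}

The next lemma divides most of a graph, in a weak sense of ``most'', into well
separated pieces of small radius.

\begin{lemma}\label{balls}
Let $\mathcal S$ be a set of vertices in a graph with $N$ vertices, and let $J$
be a positive integer. There are sets
$\mathcal C_1,\dots,\mathcal C_s\subseteq\mathcal S$, with centres
$e_i\in\mathcal C_i$, such that every vertex of $\mathcal C_i$ is within distance
$2J-2$ of $e_i$, any two of the sets are at distance at least $3$, and
$\sum_i|\mathcal C_i|\ge N^{-1/J}|\mathcal S|$.
\end{lemma}

\begin{proof}
All distances are measured in the original graph. Choose a vertex $e$ of
$\mathcal S$ that has not yet been discarded. Let $N_r$ be the number of
undiscarded vertices of $\mathcal S$ within distance $2r$ of $e$. Since $N_0=1$
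and $N_J\le N$, we have $N_{r+1}\le N^{1/J}N_r$ for some $r\le J-1$. Take the
vertices counted by $N_r$ as the next set, with centre $e$, and discard those
counted by $N_{r+1}$. Repeat until all of $\mathcal S$ has been discarded.
\end{proof}

We need the divisor bound and a consequence of the prime number theorem with its
classical error term; see \cite[Theorems 2.11 and 6.9]{MV}.

\begin{lemma}\label{primes}
Let $x$ be sufficiently large.

\textup{(a)} Every positive integer $m\le x$ has at most
$\exp(O(\log x/\log\log x))$ positive divisors.

\textup{(b)} Every subinterval of $[x,4x]$ of length $y\ge x/(\log x)^4$
contains $\gg y/\log x$ primes.
\end{lemma}

The last lemma is used only for Theorem \ref{runners}.

\begin{lemma}[Kronecker's theorem]\label{kron}
Let $u\in\R^n$. The closure of $\{tu:t\in\R\}$ in $\R^n/\Z^n$ consists of the
points $x$ such that $k\cdot x\in\Z$ for every $k\in\Z^n$ with $k\cdot u=0$.
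\end{lemma}

\section{Proof of Theorem \ref{main}}

Let $|V|=n$ and $\delta=\frac{1+\varepsilon}{2n}$, where $0<\varepsilon\le1$.
Suppose that
\begin{equation}\label{cover}
\text{for every $t\in\R$ there is a $v\in V$ with $\|tv\|\le\delta$.}
\end{equation}
Set
\[
J=\bigl\lceil\sqrt{\log\log n}\,\bigr\rceil,\qquad Q=(2n)^{2J},\qquad U=Q^4 .
\]
We shall show that (\ref{cover}) implies
\begin{equation}\label{goal}
\varepsilon\ge n^{-C_0/J}
\end{equation}
for an absolute constant $C_0$. It then follows that (\ref{cover}) is false for
$\varepsilon=2n^{-(C_0+1)/\sqrt{\log\log n}}$, which is the theorem with
$C=C_0+1$.

Let
\[
\mathcal R=\{a/b:\ a,b\in\Z,\ 1\le a,b\le U\}.
\]
This is the positive part of $\frac{Y-Y}{Y-Y}$ for $Y=\{0,1,\dots,U\}$. There are
two possibilities.
\begin{itemize}
\item[(i)] For some $v_0\in V$, at least $n/2$ elements $v\in V$ have
$v/v_0\in\mathcal R$.
\item[(ii)] The set $\mathcal S=\{(v,v')\in V\times V:\ v'/v\notin\mathcal R\}$
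has at least $n^2/2$ elements.
\end{itemize}

\medskip\noindent
{\bf Case (ii).} By the definition of $\mathcal R$, every $(v,v')\in\mathcal S$
has the property that
\begin{equation}\label{free}
av+bv'=0,\quad a,b\in\Z,\quad|a|,|b|\le U\qquad\Longrightarrow\qquad a=b=0 .
\end{equation}
Thus $v$ and $v'$ behave, up to height $U$, like a basis of a plane. We first
count linear relations in an actual plane.

A vector of $\Q^2$ has {\em height at most $Q$} if it equals
$(\alpha,\beta)/\gamma$ for integers $\alpha,\beta,\gamma$ of absolute value at
most $Q$. A {\em plane relation} consists of non-zero vectors
$y_1,y_2,y_3\in\Q^2$ and integers $a_1,a_2,a_3$ such that
\[
a_1y_1+a_2y_2+a_3y_3=0,\qquad\gcd(a_1,a_2,a_3)=1 .
\]
Let $\Delta$ be the largest number of positive divisors of a positive integer
not exceeding $2Q^6$. As $\log Q\ll J\log n$ and $J^2\ll\log\log n$, Lemma
\ref{primes}(a) gives
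\begin{equation}\label{Delta}
\Delta\le n^{O(1/J)} .
\end{equation}

\begin{lemma}\label{plane}
One can assign to each plane relation an index $i$ with $a_i\ne0$, called its
{\em apex}, so that the following holds. Fix $h\ge1$ and an index $i$, and fix the
two vectors $y_j$, $j\ne i$, linearly independent and of height at most $Q$.
Then at most $18\Delta^3h$ plane relations with these two vectors have apex $i$
and $\max_j|a_j|\le h$.
\end{lemma}

\begin{proof}
Write $y_j=\lambda_ju_j$, where $\lambda_j$ is a positive rational and
$u_j\in\Z^2$ has coprime entries. Let $(m_1,m_2,m_3)$ be the triple of positive
integers proportional to $(\lambda_1,\lambda_2,\lambda_3)$ with
$\gcd(m_1,m_2,m_3)=1$. Put
\[
q_1=\gcd(m_2,m_3),\qquad q_2=\gcd(m_1,m_3),\qquad q_3=\gcd(m_1,m_2).
\]
These are pairwise coprime, and $\gcd(q_j,m_j)=1$. Hence
\[
m_1=q_2q_3r_1,\qquad m_2=q_1q_3r_2,\qquad m_3=q_1q_2r_3
\]
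for some positive integers $r_j$. The equation $\sum_ja_jm_ju_j=0$ shows that
$q_j$ divides both entries of $a_jm_ju_j$, and so $q_j\mid a_j$. Write
$a_j=q_jb_j$ and $w_j=r_ju_j\in\Z^2$. On dividing by $q_1q_2q_3$ we obtain
\begin{equation}\label{reduced}
b_1w_1+b_2w_2+b_3w_3=0,\qquad\gcd(b_1,b_2,b_3)=1 .
\end{equation}
Define the apex to be the least $i$ for which $|b_i|$ is maximal. Then
$a_i\neq0$.

The count is the same for each index, so let $i=3$, and let $y_1,y_2$ be given.
The fraction
\[
\frac{\lambda_1}{\lambda_2}=\frac{q_2r_1}{q_1r_2}
\]
is in lowest terms, and its numerator and denominator are at most $Q^2$. So
there are at most $\Delta^2$ choices of $(q_1,q_2)$. Each choice determines
$r_1,r_2$, which are coprime, and hence $w_1,w_2$. Moreover,
$0<|\det(w_1,w_2)|\le2Q^6$.

By (\ref{reduced}), $b_3$ divides both $b_1\det(w_1,w_2)$ and
$b_2\det(w_1,w_2)$. Since $\gcd(b_1,b_2,b_3)=1$, it divides $\det(w_1,w_2)$. This
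leaves at most $2\Delta$ choices of $b_3$, and then at most $h/|b_3|$ choices of
$q_3$.

It remains to choose $b_1,b_2$. They satisfy
\[
b_1w_1+b_2w_2\equiv0\pmod{b_3},\qquad|b_1|,|b_2|\le|b_3| .
\]
The four entries of $w_1,w_2$ have greatest common divisor $\gcd(r_1,r_2)=1$.
The Smith normal form of the matrix $(w_1\ w_2)$ therefore has first entry $1$,
and the congruence has at most $|b_3|$ solutions modulo $b_3$. So there are at
most $9|b_3|$ choices of $(b_1,b_2)$.

These data determine $a_1,a_2,a_3$, and hence $y_3$. Multiplying the numbers of
choices gives the bound.
\end{proof}

We now transfer this count to $V$. Call a matrix in $GL_2(\Q)$ {\em small} if it
is of the form $A/c$, where $c$ and the entries of $A$ are integers of absolute
value at most $n$. Regard the elements of $V\times V$ as column vectors. Join $e$
and $f$ by an edge if $f=Me$ for some $M$ such that both $M$ and $M^{-1}$ are
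small. If $f$ is within distance $2J$ of $e$ in this graph, then $f=Me$ for an
invertible matrix $M$ whose rows have height at most $(2n)^{2J}=Q$.

Apply Lemma \ref{balls} to this graph and the set $\mathcal S$. Let
$\mathcal S'$ be the union of the resulting sets $\mathcal C_i$, so that
\begin{equation}\label{size}
|\mathcal S'|\ge\tfrac12n^{2-2/J}.
\end{equation}
Let $\mathcal C_i^+$ consist of the vertices within distance $1$ of
$\mathcal C_i$. The sets $\mathcal C_i^+$ are pairwise disjoint, and so
$\sum_i|\mathcal C_i^+|\le n^2$.

For $1\le h\le n$, let $T(h)$ be the number of solutions of
\begin{equation}\label{triple}
a_1v_1+a_2v_2+a_3v_3=0,\qquad(v_1,v_2)\in\mathcal S',\quad v_3\in V,
\end{equation}
with integers $a_j$ such that $\gcd(a_1,a_2,a_3)=1$ and $\max_j|a_j|\le h$. We
claim that
\begin{equation}\label{Tbound}
T(h)\le54\Delta^3hn^2 .
\end{equation}

To see this, fix one of the sets $\mathcal C=\mathcal C_i$, with centre
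$(z,z')\in\mathcal S$. Every speed $v$ occurring in a pair of $\mathcal C^+$ can
be written as
\[
v=y(v)\cdot(z,z'),
\]
where $y(v)\in\Q^2$ is non-zero and has height at most $Q$. The vector $y(v)$ is
unique by (\ref{free}), since $2Q^2\le U$. If $(v,v')\in\mathcal C^+$, then
$y(v)$ and $y(v')$ are the rows of an invertible matrix, and so are linearly
independent.

Consider a solution counted by $T(h)$ with $(v_1,v_2)\in\mathcal C$. By
(\ref{free}) we have $a_3\ne0$, and therefore $(a_1,a_2)\ne(0,0)$. If $a_2\ne0$,
then $(v_1,v_3)\in\mathcal C^+$, as is shown by the mutually inverse small
matrices
\[
\frac1{a_3}\begin{pmatrix}a_3&0\\-a_1&-a_2\end{pmatrix},\qquad
\frac1{a_2}\begin{pmatrix}a_2&0\\-a_1&-a_3\end{pmatrix}.
\]
Likewise, if $a_1\ne0$, then $(v_3,v_2)\in\mathcal C^+$. Thus $y(v_3)$ is
defined. Furthermore, whenever $a_j\neq0$, the two speeds other than $v_j$ form a
pair in $\mathcal C^+$, in an order depending only on $j$.

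The vector $\sum_ja_jy(v_j)$ is orthogonal to $(z,z')$. After clearing
denominators, its entries are integers of absolute value at most $3nQ^3\le U$.
By (\ref{free}), it vanishes. Our solution therefore gives a plane relation,
from which it can be recovered. Classify these relations by their apex and by
the pair of $\mathcal C^+$ opposite the apex. Lemma \ref{plane} shows that there
are at most $3|\mathcal C^+|\cdot18\Delta^3h$ of them. Summing over
$\mathcal C$ proves (\ref{Tbound}).

We can now estimate the overlap. Let
\[
F=\sum_{v\in V}1_{B_v},\qquad G=\sum_{(v,v')\in\mathcal S'}1_{B_v}1_{B_{v'}} .
\]
By (\ref{cover}), $F\ge1$ everywhere, while $\int(F-1)=2\delta n-1=\varepsilon$.
Lemma \ref{bohr}(a) and (\ref{size}) give
\begin{equation}\label{second}
\int G\ge2\delta^2|\mathcal S'|\ge\tfrac14n^{-2/J}.
\end{equation}

Next apply Lemma \ref{bohr}(b) to each term of $GF$. The zero vector $m$ is
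counted at most $n^3$ times in all. Every other $m$ is a multiple of a vector $a$
as in (\ref{triple}), and each such $a$ has at most $2n/\max_j|a_j|$ non-zero
multiples in the relevant range. Split the values of $\max_j|a_j|$ into dyadic
intervals. By (\ref{Tbound}), each interval contributes $O(\Delta^3n^3)$
vectors, and so
\begin{equation}\label{third}
\int GF\ll\Delta^3\log n .
\end{equation}

The two entries of a pair in $\mathcal S'$ are distinct, so $G\le F(F-1)$. Hence
$G\le(GF)^{1/2}(F-1)^{1/2}$, and the Cauchy--Schwarz inequality yields
\[
\Bigl(\int G\Bigr)^2\le\varepsilon\int GF .
\]
By (\ref{second}), (\ref{third}) and (\ref{Delta}), we conclude that
\[
\varepsilon\gg\frac{n^{-4/J}}{\Delta^3\log n}\ge n^{-O(1/J)} .
\]
This proves (\ref{goal}) in Case (ii).

\medskip\noindent
{\bf Case (i).} Let $X=\{v/v_0:v\in V\}$. Rescaling time shows that
(\ref{cover}) holds with $X$ in place of $V$. Write each $x\in X$ in lowest terms
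as $\alpha_x/\beta_x$. The set $X_0=X\cap\mathcal R$ has at least $n/2$ elements,
and $\alpha_x,\beta_x\le U$ for all of them. Nothing is known about the remaining
elements of $X$.

We shall choose a random time at which many of the numbers $tx$ lie very near
non-zero multiples of $1/p$, for a prime $p$. This improves the union bound. The
danger is an element $x$ whose numerator is divisible by $p$, and a single
element outside $X_0$ may have this property for all the primes of interest. To
avoid it, we clear the denominators of $X_0$ only in part, so that any such
element stays nearly equidistributed.

Put
\[
K=\lceil C_1\log n\log U\rceil,\qquad\eta=\frac1{16KnU},\qquad
D_0=n^2U^{4\log n},
\]
where $C_1$ is a large absolute constant to be chosen below. For large $n$ we
have $80\le K\le(\log n)^3$ and $1/\eta\le U^2$.

Let $\mathcal P$ be the set of primes dividing $\prod_{x\in X_0}\beta_x$.
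Consider the random integer $L=\prod_{\ell\in\mathcal P}\ell^{e_\ell}$, where the
$e_\ell$ are independent non-negative integers with
\[
\Prob(e_\ell\ge j)=\ell^{-j/\log U}\qquad(j=0,1,2,\dots).
\]
For every positive integer $b$ we have $\Prob(b\mid L)\le b^{-1/\log U}$, with
equality if all the prime factors of $b$ are in $\mathcal P$. Let
$\gamma_x=\beta_x/\gcd(\beta_x,L)$ be the denominator of $Lx$, and let
\[
X_1=\{x\in X_0:\ \gamma_x=1\}.
\]

Each element of $X_0$ lies in $X_1$ with probability at least $1/e$. Therefore
$|X_1|\ge|X_0|/10$ with probability at least $1/e-1/10>1/4$. On the other hand,
$\beta_x/\gamma_x$ divides $L$. So if $x\in X$ and $\beta_x>D_0$, a union bound
over the possible values of $\gamma_x$ gives
\[
\Prob(\gamma_x\le n^2)\le n^2(\beta_x/n^2)^{-1/\log U}\le n^{-2}.
\]
We may thus fix $L$ in such a way that
\begin{equation}\label{Lchoice}
|X_1|\ge\frac n{20},\qquad\text{and}\qquad
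\beta_x\le D_0\ \text{ for all $x\in X$ with $\gamma_x\le n^2$.}
\end{equation}

Call $x\in X$ {\em rigid} if $\gamma_x\le n^2$ and $\eta x\le n^2$. All the
elements of $X_1$ are rigid. If $x$ is rigid, then (\ref{Lchoice}) gives
$\alpha_x=x\beta_x\le n^2U^2D_0$. Hence $\log\alpha_x\ll\log n\log U$, and
$\alpha_x$ has $O(\log U)$ prime factors greater than $n$. The set $\mathcal P$
contains at most $n\log U$ primes greater than $n$. Altogether, only
$O(n\log U)$ primes greater than $n$ divide $L$ or the numerator of a rigid
element. The implied constant does not depend on $C_1$.

Now consider the disjoint intervals
\[
\Bigl[\frac{j+1/4}{\delta},\ \frac{j+1/2}{\delta}\Bigr],\qquad
j\in\Z,\quad K\le j<2K .
\]
They lie in $[Kn,4Kn]$ and have length at least $n/4$. By Lemma
\ref{primes}(b), together they contain $\gg Kn/\log n\ge C_1n\log U$ primes. If
$C_1$ is large enough, we can therefore fix a prime $p$ and an integer $j\ge K$
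such that
\begin{equation}\label{pchoice}
j+\tfrac14\le\delta p\le j+\tfrac12,\qquad p\le4Kn,
\end{equation}
and such that $p\nmid L\alpha_x$ for every rigid $x$.

Let $D=\prod_{x\in X}\beta_x$. Define the random time
\[
t=\frac{L(a+pi)}{p}+\sigma,
\]
where $a\in\{1,\dots,p-1\}$, $i\in\{0,\dots,D-1\}$ and $\sigma\in[0,\eta]$ are
uniform and independent. We estimate $P_x=\Prob(\|tx\|\le\delta)$ for each
$x\in X$.

Suppose first that $x$ is not rigid. If $\gamma_x>n^2$, then, given $a$ and
$\sigma$, the number $tx$ is uniform modulo $1$ on a coset of
$\gamma_x^{-1}\Z/\Z$. If $\eta x>n^2$, then, given $a$ and $i$, it is uniform on
a real interval of length greater than $n^2$. In either case
\begin{equation}\label{loose}
P_x\le2\delta+n^{-2}.
\end{equation}

Suppose next that $x$ is rigid, and write $\gamma=\gamma_x$. The numerator of
$Lx$ is coprime to $p\gamma$. Also, $a+pi$ is uniform among the $(p-1)\gamma$
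residue classes modulo $p\gamma$ that are not divisible by $p$. Consequently,
given $\sigma$, the probability that $\|tx\|\le\delta$ equals
$g(\sigma x)/((p-1)\gamma)$, where
\[
g(\theta)=\Bigl|\Bigl\{k\in\Z:\ p\nmid k,\
\Bigl|\frac k{p\gamma}+\theta\Bigr|\le\delta\Bigr\}\Bigr| .
\]
Let $g_0(\theta)$ be the same count without the condition $p\nmid k$. The
function $g_0-2\delta p\gamma$ has period $1/(p\gamma)$, has mean zero, and is at
most $1$ in absolute value.

If $\eta x\le\delta$, then $k=0$ is counted by $g_0(\sigma x)$ but not by
$g(\sigma x)$, and so $g(\sigma x)\le2\delta p\gamma$. If $\eta x>\delta$, then
the average of $g_0$ over $[0,\eta x]$ is at most
\[
2\delta p\gamma+\frac1{p\gamma\eta x}\le2\delta p\gamma+\frac1{\delta p}
\le2\delta p\gamma+\frac1K .
\]
Thus every rigid $x$ satisfies
\begin{equation}\label{rigid}
P_x\le\frac{2\delta p+1/K}{p-1}.
\end{equation}

For $x\in X_1$ we can do better. Here $\gamma=1$, and
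$0\le p\sigma x\le4Kn\eta U=\frac14$. By (\ref{pchoice}), every $k$ counted by
$g(\sigma x)$ has $0<|k|\le j$. Hence
\begin{equation}\label{gain}
P_x\le\frac{2j}{p-1}\le\frac{2\delta p-1/2}{p-1}\qquad(x\in X_1).
\end{equation}

By (\ref{cover}), the probabilities $P_x$ add up to at least $1$. We sum
(\ref{loose}), (\ref{rigid}) and (\ref{gain}), recalling that
$2\delta n=1+\varepsilon$ and $|X_1|\ge n/20$. This gives
\[
1\le\frac{(1+\varepsilon)p+n/K-n/40}{p-1}+\frac1n .
\]
Since $K\ge80$ and $p\le4Kn$, it follows that
\[
\varepsilon p\ge\frac n{80}-1-4K\ge\frac n{100},
\]
and so
\[
\varepsilon\ge\frac1{400K}\gg\frac1{(\log n)^3}.
\]
This is stronger than (\ref{goal}), and Theorem \ref{main} is proved. $\Box$

\section{Proof of Theorem \ref{runners}}

Fix one of the runners, and let $u=(u_1,\dots,u_n)$ be the vector of speeds of
the others relative to this one. All the $u_i$ are non-zero. Put
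$\delta=\frac1{2n}+n^{-1-C/\sqrt{\log\log n}}$. We need a time $t>0$ such that
$\|tu_i\|>\delta$ for all $i$.

Let $E$ be the set of $x\in\R^n$ such that $k\cdot x=0$ for every $k\in\Z^n$ with
$k\cdot u=0$. This subspace contains $u$ and is defined over $\Q$, so its
rational points are dense in it. It therefore contains an integer vector $w$ with
no zero coordinate. Enlarge $\{|w_1|,\dots,|w_n|\}$, if necessary, to a set of
$n$ positive integers. By Theorem \ref{main}, there is a real $s$ with
$\|sw_i\|>\delta$ for all $i$.

As $sw\in E$, Lemma \ref{kron} shows that $sw$ lies, modulo $\Z^n$, in the
closure of $\{tu:t\in\R\}$. The inequalities are strict, so $\|tu_i\|>\delta$ for
some real $t$ and all $i$. Clearly $t\ne0$, and we may replace $t$ by $|t|$.
$\Box$

\begin{thebibliography}{99}

\bibitem{A} B. Awerbuch, {\em Complexity of network synchronization},
J. ACM {\bf 32} (1985), 804--823.

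\bibitem{B} B. Bedert, {\em Riesz products and the Lonely Runner Conjecture: a
wider gap of loneliness}, preprint (2025), arXiv:2511.16636.

\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, {\em A sum-product estimate in
finite fields, and applications}, Geom. Funct. Anal. {\bf 14} (2004), 27--57.

\bibitem{Ch} Y.-G. Chen, {\em View-obstruction problems and a generalization in
$E^n$}, Acta Math. Sinica {\bf 37} (1994), 551--562.

\bibitem{CC} Y.-G. Chen and T. W. Cusick, {\em The view-obstruction problem for
$n$-dimensional cubes}, J. Number Theory {\bf 74} (1999), 126--133.

\bibitem{C} T. W. Cusick, {\em View-obstruction problems}, Aequationes Math.
{\bf 9} (1973), 165--170.

\bibitem{G} M. Z. Garaev, {\em An explicit sum-product estimate in
$\mathbb F_p$}, Int. Math. Res. Not. (2007), Art. ID rnm035.

\bibitem{HR} H. A. Helfgott and M. Rudnev, {\em An explicit incidence theorem in
$\mathbb F_p$}, Mathematika {\bf 57} (2011), 135--145.

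\bibitem{MV} H. L. Montgomery and R. C. Vaughan, {\em Multiplicative Number
Theory I. Classical Theory}, Cambridge University Press, 2007.

\bibitem{PS} G. Perarnau and O. Serra, {\em Correlation among runners and some
results on the lonely runner conjecture}, Electron. J. Combin. {\bf 23} (2016),
Paper 1.50.

\bibitem{PS2} G. Perarnau and O. Serra, {\em The Lonely Runner Conjecture turns
60}, arXiv:2409.20160.

\bibitem{R} M. Rosenfeld, {\em The lonely runner conjecture holds for eight
runners}, preprint (2025), arXiv:2509.14111.

\bibitem{T} T. Tao, {\em Some remarks on the lonely runner conjecture},
Contrib. Discrete Math. {\bf 13} (2018), no.~2, 1--31.

\bibitem{W} J. M. Wills, {\em Zwei S\"atze \"uber inhomogene diophantische
Approximation von Irrationalzahlen}, Monatsh. Math. {\bf 71} (1967), 263--269.

\end{thebibliography}

\end{document}
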